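# Approximating treewidth in time linear in the graph and polynomial in the width

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the time needed to find a good tree decomposition of a graph with $n$ vertices and treewidth $k$. Earlier algorithms that achieve width polynomial in $k$ are either exponential in $k$ or superlinear in $n$. We show that both costs can be avoided at once. In time $k^{O(1)}n$, a deterministic algorithm finds a decomposition of width $O(k\log k)$, and a randomized algorithm finds one of width $O(k\sqrt{\log k})$. The latter matches the best guarantee known in polynomial time. With an additive term $2^{k^{O(1)}}$ in the running time, the width drops to $4k+7$. The algorithms rest on the correspondence between vertex separators and ranks of submatrices of a generic covariance matrix, which lets each separator be found while reading only a small part of the graph.

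## 1. Introduction

Almost every algorithm for graphs of small treewidth begins by constructing a tree decomposition, and this step has been studied for four decades. When the treewidth $k$ is a constant, it takes linear time. Bodlaender (1996) finds an optimal decomposition of an $n$-vertex graph in time $2^{O(k^3)}n$. In time $2^{O(k)}n$, Bodlaender et al. (2016) obtain width $5k+4$ and Korhonen (2021) obtains width $2k+1$.

When $k$ is larger, one turns to polynomial-time approximation. Amir (2010) achieves width $O(k\log k)$, and Feige, Hajiaghayi and Lee (2008) achieve $O(k\sqrt{\log k})$. Under the Small Set Expansion hypothesis no constant ratio is possible (Wu et al., 2014). The running times of these algorithms are far from linear in $n$.

In many applications neither type of algorithm is adequate. Given a decomposition of width $k$, a sparse linear system can be solved with $k^{O(1)}n$ operations, and so can the basic inference problems of a Gaussian graphical model. Finding the decomposition is then the bottleneck. For this reason Fomin et al. (2018) designed an algorithm that finds width $O(k^2)$ in time $O(k^7n\log n)$. Later methods based on fast flow algorithms also carry logarithmic factors, both in the time and in the width; see, for example, Dong and Ye (2024). To the best of our knowledge, the following problem has remained open since the work of Fomin et al.

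> **Find a tree decomposition of width $k^{O(1)}$ in time $k^{O(1)}n$.**

We solve this problem, with width $O(k\log k)$ deterministically and $O(k\sqrt{\log k})$ with high probability. The polynomials in $k$ have large degree, and we make no attempt to optimize them.

The starting point is an idea of Lugosi, Truszkowski, Velona and Zwiernik (2021), who recover a hidden graphical model from few entries of its covariance matrix $\Sigma$. For generic $\Sigma$, the rank of the block $\Sigma_{A,B}$ is the size of a smallest separator of $A$ and $B$. They identify the vertices of a separator by checking whether ranks increase when rows and columns are added. This lets them run a divide-and-conquer algorithm while reading a tiny fraction of the input.

In our problem the graph is known, but we cannot afford to read it anew for each separator. We therefore put a random covariance matrix on a piece of the graph, and use rank tests to discard vertices that no separation of the boundary of the piece needs. What remains has size $k^{O(1)}$. These small graphs, which we call sketches, are stored in a balanced hierarchy and answer separator queries in logarithmic time.

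A second idea removes the logarithm. We let the hierarchy decide which vertex is handled next, going from its root to its leaves. Each query is then confined to the subtree of the current node, and its cost is proportional to the height of that subtree. The heights of all nodes add up to $O(n)$.

Several ingredients are due to others. The existence of small sketches is the cut-covering lemma of Kratsch and Wahlström (2020). Section 3 recasts their argument in terms of $\Sigma$, since we need to control its error probability in linear total time. Storing cut-preserving graphs along a decomposition goes back to Hagerup et al. (1998). The top-down scheme is that of Robertson and Seymour (1995), and Bodlaender et al. (2016) run it on a data structure, exponential in $k$, built from an older decomposition. What is new here is the order of processing, with its linear bound, and its combination with sketches of polynomial size. A related goal, linear time with no multiplicative dependence on the parameter, is pursued for Courcelle's theorem by Korhonen, Lokshtanov and Saurabh (2026).

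## 2. Preliminaries and overview of the results

We fix notation, state the results we rely on, and summarize our theorems. Algorithms run on a word RAM with words of $\Theta(\log n)$ bits. We assume $2\le k\le n$.

### 2.1 Graph-theoretic definitions

Graphs are finite, simple and undirected. For a vertex set $C$, we write $N(C)$ for the set of vertices outside $C$ with a neighbor in $C$. We write $N[v]$ for $v$ together with its neighbors.

A *tree decomposition* of $G$ is a tree whose nodes carry vertex sets, called bags. The ends of every edge share a bag, and the bags containing any given vertex form a nonempty subtree. The *width* is the largest bag size minus one, and $\mathrm{tw}(G)$ is the smallest possible width.

A set $Z$ *separates* $A$ and $B$ in a graph $F$ if it meets every path from $A$ to $B$, including paths with one vertex. In particular, $Z\supseteq A\cap B$. The least size of such a set is $\kappa_F(A,B)$. A set $Z$ is a *$\beta$-balanced separator of $S$* if every component of $F-Z$ contains at most $\beta|S|$ vertices of $S$.

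We use three standard facts about a graph of treewidth at most $k$; see Bodlaender (1998).

- All its minors have treewidth at most $k$.
- It has at most $k$ times as many edges as vertices.
- Every vertex set has a $\frac12$-balanced separator of size at most $k+1$.

By the second fact, inputs with more than $kn$ edges can be rejected at once.

Given a linear order of the vertices, let $C_v$ be the component containing $v$ after all vertices before $v$ are deleted. Put $\Gamma_v=N(C_v)$. The *width of the order* is $\max_v|\Gamma_v|$. The following is the usual description of treewidth by elimination orders.

**Lemma 1.** *If an order has width $w$, then the sets $\Gamma_v\cup\{v\}$ are the bags of a tree decomposition of width at most $w$ with $n$ nodes. These sets and the tree can be computed in time $(w+1)^{O(1)}n$.*

Indeed, the parent of $v$ is the last vertex of $\Gamma_v$, and the roots are joined arbitrarily. The set $\Gamma_v$ consists of the earlier neighbors of $v$ and the sets $\Gamma_u\setminus\{v\}$ of its children $u$.

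For $R\subseteq V(F)$, the *torso* $F\langle R\rangle$ has vertex set $R$. Two vertices are adjacent in it if $F$ has a path between them with no inner vertex in $R$. A torso of a torso of $F$ is a torso of $F$. Cutting paths at their vertices in $R$ gives the next lemma.

**Lemma 2.** *Let $Z\subseteq R$. Two vertices of $R\setminus Z$ are connected in $F-Z$ if and only if they are connected in $F\langle R\rangle-Z$.*

Thus, for $A,B\subseteq R$, the separators of $A$ and $B$ in the torso are exactly their separators in $F$ that lie in $R$.

### 2.2 Covariance matrices and separators

Let $K$ be the symmetric matrix indexed by $V(F)$ that has independent indeterminates on the diagonal and at the edges of $F$, and zeros elsewhere.

**Theorem 3** (Sullivant, Talaska and Draisma, 2010, Theorem 2.15). *For all $A,B\subseteq V(F)$, the block $(K^{-1})_{A,B}$ has rank $\kappa_F(A,B)$ over the field of rational functions.*

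This is the theorem on which Lugosi et al. build. They state it for a connected graph and generic positive definite $K$. The form above follows because the positive definite choices form an open set, and $K$ is block diagonal over the components.

Substitute numbers for the indeterminates. We call $\Sigma=K^{-1}$ *generic* if it exists and $\operatorname{rank}\Sigma_{A,B}=\kappa_F(A,B)$ for all $A,B$. We will not need $\Sigma$ to be positive definite.

**Lemma 4.** *Let $F$ have $\nu$ vertices, and substitute independent uniform integers from $\{1,\dots,2^\lambda\}$. Then $\Sigma$ is generic with probability at least $1-\nu(4^\nu+1)2^{-\lambda}$.*

*Proof.* Substitution cannot increase a rank. By Jacobi's identity, each minor of $K^{-1}$ is, up to sign, a minor of $K$ divided by $\det K$. It therefore suffices that $\det K$ and one suitable minor for each pair $(A,B)$ stay nonzero. These are at most $4^\nu+1$ nonzero polynomials of degree at most $\nu$. The Schwartz–Zippel lemma gives the bound. ∎

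On small graphs we find balanced separators with the following algorithm.

**Theorem 5** (Feige, Hajiaghayi and Lee, 2008). *There are a constant $c$ and a randomized polynomial-time algorithm with the following property. Suppose a vertex set $S$ of a graph on $\nu\ge2$ vertices has a $\frac23$-balanced separator of size at most $r$. Then, with probability at least $\frac12$, the algorithm returns a $\frac34$-balanced separator of $S$ of size at most $cr\sqrt{\log\nu}$.*

### 2.3 Overview of the main results

Our first result brings the best known polynomial-time guarantee down to linear time.

**Theorem 16** (Simplified version). *If $\mathrm{tw}(G)\le k$, a tree decomposition of width $O(k\sqrt{\log k})$ can be found in time $k^{O(1)}n$ with probability at least $1-1/n$.*

All the difficult work is done on graphs with $k^{O(1)}$ vertices, so it can be done in advance. This gives a constant ratio, with an exponential term that is added to the running time and does not multiply it.

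**Theorem 17** (Simplified version). *Width $4k+7$ can be achieved deterministically in time $k^{O(1)}n+2^{k^{O(1)}}$.*

Finally, the problem stated in the introduction has a deterministic solution.

**Theorem 19** (Simplified version). *Width $O(k\log k)$ can be achieved deterministically in time $k^{O(1)}n$.*

## 3. Sketches of graphs with few terminals

In this section we replace a graph by a small torso in which a given set of vertices, the terminals, is just as easy to separate.

**Definition.** Let $T\subseteq V(F)$. A *sketch* of $(F,T)$ is a torso $H=F\langle R\rangle$ with $T\subseteq R$ such that $\kappa_H(A,B)=\kappa_F(A,B)$ for all $A,B\subseteq T$.

A sketch for $T$ is also a sketch for every subset of $T$. If $H$ is a sketch of $(F,T)$, then every sketch of $(H,T)$ is a sketch of $(F,T)$.

### 3.1 Gluing and balanced separators

**Lemma 6.** *Let $F=F_1\cup F_2$, where $V(F_1)\cap V(F_2)\subseteq T_1\subseteq V(F_1)$. Let $H_1$ be a torso of $F_1$ containing $T_1$. Then $H_1\cup F_2$ is a torso of $F$. If $H_1$ is a sketch of $(F_1,T_1)$, then $H_1\cup F_2$ is a sketch of $(F,\,T_1\cup V(F_2))$.*

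*Proof.* Put $T=T_1\cup V(F_2)$. Every edge at a vertex outside $T$ belongs to $F_1$, which gives the first claim.

Let $A,B\subseteq T$, and let $Z$ be a minimum separator of $A$ and $B$ in $F$. Let $W$ be the set of vertices reachable from $A\setminus Z$ in $F-Z$. Define
$$A_1=T_1\cap(W\cup Z),\qquad B_1=T_1\setminus W .$$
The set $Z\cap V(F_1)$ separates $A_1$ and $B_1$ in $F_1$. Since $H_1$ is a sketch, so does some $Z_1\subseteq V(H_1)$ of no larger size. This set contains $A_1\cap B_1=T_1\cap Z$. Hence
$$Z'=(Z\setminus V(F_1))\cup Z_1$$
lies in $H_1\cup F_2$, has size at most $|Z|$, and contains $Z\cap T$.

Suppose a path from $A$ to $B$ avoids $Z'$, and list its vertices in $T$ in order. None is in $Z$, the first is in $W$, and the last is not. So two consecutive listed vertices satisfy $x\in W$ and $y\notin W\cup Z$. They are not adjacent, and therefore the subpath between them runs in $F_1$. It joins $A_1$ to $B_1$ and avoids $Z_1$, a contradiction. Thus $Z'$ separates $A$ and $B$. ∎

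**Lemma 7.** *Let $H$ be a torso of $F$ containing $S$.*

*(i) Every $\beta$-balanced separator of $S$ in $H$ is one in $F$.*

*(ii) If $H$ is a sketch of $(F,S)$ and $\mathrm{tw}(F)\le k$, then $S$ has a $\frac23$-balanced separator of size at most $k+1$ in $H$.*

*Proof.* Part (i) follows from Lemma 2.

For (ii), take a $\frac12$-balanced separator $Z$ of $S$ in $F$ with $|Z|\le k+1$. Collect components of $F-Z$ in decreasing order of their share of $S$, until they hold at least $|S|/3$ vertices of $S$ or none remain. This splits $S\setminus Z$ into two sets $S_1,S_2$, each of size at most $\frac23|S|$, which $Z$ separates.

Put $A=S_1\cup(S\cap Z)$ and $B=S_2\cup(S\cap Z)$. Then $\kappa_H(A,B)=\kappa_F(A,B)\le k+1$. After a minimum separator of $A$ and $B$ is deleted from $H$, each component meets $S$ only in $S_1$ or only in $S_2$. ∎

### 3.2 Finding a small sketch

A vertex $v\notin T$ is *essential* if, for some $A,B\subseteq T$, it lies in every minimum separator of $A$ and $B$. If $v\notin T$ is not essential, then the torso on $V(F)\setminus\{v\}$ is a sketch of $(F,T)$.

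There are exponentially many pairs $(A,B)$, but one covariance matrix handles all of them. Number the vertices $1,\dots,\nu$, let $q=|T|$, and let $\Sigma$ be generic. For $v\notin T$, let $P_v\subseteq\mathbb Q^T$ be the row space of $\Sigma_{N[v],T}$. Put
$$\pi_v=(1,v,\dots,v^{q-1}),\qquad \mathcal U_v=P_v\otimes P_v\otimes\pi_v\subseteq\mathbb Q^{q^3}.$$

**Lemma 8.** *If $v$ is essential, then $\mathcal U_v$ is not contained in the sum of the spaces $\mathcal U_u$ with $u\notin T\cup\{v\}$.*

*Proof.* Let $v$ be essential for $(A,B)$, let $Z$ be a minimum separator, and put $r=|Z|\le q$. Any set that separates $Z$ and $B$ also separates $A$ and $B$. Hence $\kappa_F(Z,B)=r$.

We claim that $\kappa_F(Z\cup N[v],B)>r$. Otherwise some $Z'$ of size $r$ separates these sets. It is then a minimum separator of $A$ and $B$, so $v\in Z'$. As $Z'\setminus\{v\}$ is too small to separate, some path from $A$ to $B$ meets $Z'$ only in $v$. Since $v\notin B$, the part of this path after $v$ joins $N[v]$ to $B$ and avoids $Z'$. This contradiction proves the claim.

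By genericity, adding the rows $N[v]$ to $\Sigma_{Z,B}$ increases the rank. So there is a vector $\varphi\in\mathbb Q^T$, supported on $B$, with
$$\Sigma_{Z,T}\,\varphi=0,\qquad \Sigma_{N[v],T}\,\varphi\ne0 .$$

Now let $u\notin Z\cup T$ have no path to $B$ in $F-Z$. Then $Z$ separates $Z\cup N[u]$ and $B$, so adding the rows $N[u]$ to $\Sigma_{Z,B}$ does not increase the rank. Therefore $\varphi$ annihilates $P_u$.

Exchanging $A$ and $B$ gives a vector $\psi$ that does not annihilate $P_v$, but annihilates $P_u$ whenever $u\notin Z\cup T$ has no path to $A$ in $F-Z$. Finally, let $\chi\in\mathbb Q^q$ be the coefficient vector of the polynomial $\prod_{u\in Z\setminus\{v\}}(\xi-u)$. It annihilates $\pi_u$ for $u\in Z\setminus\{v\}$, but not $\pi_v$.

Every vertex outside $Z$ is cut off from $A$ or from $B$. Thus $\varphi\otimes\psi\otimes\chi$ vanishes on $\mathcal U_u$ for every $u\ne v$, and does not vanish on $\mathcal U_v$. ∎

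**Algorithm 1: Reduce$(F,T)$**

1. While $F$ has more than $|T|^3$ vertices outside $T$:
   - Draw $K$ as in Lemma 4 and compute the spaces $\mathcal U_v$.
   - Choose $v\notin T$ such that $\mathcal U_v$ lies in the sum of the preceding spaces. If $K$ is singular, choose any $v\notin T$.
   - Replace $F$ by its torso on $V(F)\setminus\{v\}$.
2. Return $F$.

**Proposition 9.** *Reduce always returns a torso that contains $T$ and has at most $|T|+|T|^3$ vertices. For any fixed $a$, it can be run on a $\nu$-vertex graph in time $\nu^{O(1)}$ so that it returns a sketch with probability at least $1-n^{-a}$. In particular, a sketch of this size always exists.*

*Proof.* The spaces lie in dimension $|T|^3$, so the required vertex exists. When $\Sigma$ is generic, Lemma 8 shows that this vertex is not essential. There are at most $\nu$ iterations, so $\lambda=O(\nu+\log n)$ gives the stated probability.

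All the linear algebra can be done exactly, by fraction-free elimination on the integer matrix $\det(K)\Sigma$ and on products of its entries. This takes $\nu^{O(1)}$ operations on integers of $\nu^{O(1)}\log n$ bits, and each such integer occupies $\nu^{O(1)}$ words. ∎

## 4. Separator queries in bounded treewidth graphs

In this section we are given a tree decomposition of $G$ of some width $w$. We build a data structure whose query time depends on the height of a subtree, and not on $n$.

### 4.1 Dissections

A *dissection* consists of a rooted binary tree and a partition of $V(G)$ into possibly empty sets $M_t$, one for each node $t$. Each node also has a positive integer *level* $h(t)$, larger than the levels of its children. If $v\in M_t$, we call $t$ the *home* of $v$. Let $I_t$ be the union of the sets $M_{t'}$ over the subtree of $t$, and put $\partial_t=N(I_t)$.

The dissection has *order* $b$ if the following hold.

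- **(D1)** The homes of adjacent vertices are equal, or one is an ancestor of the other.
- **(D2)** $|M_t|\le b$ and $|\partial_t|\le b$ for all $t$.
- **(D3)** At most $3n(11/12)^{i-1}$ nodes have level $i$.

By (D3), all levels are $O(\log n)$, and
$$\sum_t h(t)=O(n). \tag{1}$$
The construction below uses the tree clustering of Frederickson (1997).

**Lemma 10.** *From a tree decomposition of width $w$ with at most $n$ nodes, a dissection of order $b=3(w+1)$ can be computed in time $b^{O(1)}n$.*

*Proof.* By copying bags, make the tree have maximum degree three and at most $3n$ nodes. Call a tree edge *good* if the degrees of its ends sum to at most four. In each round, contract a maximal matching of good edges. The maximum degree stays at most three.

Suppose the current tree has $x\ge3$ nodes, of which $x_3$ have degree three. Its $x_3+2$ leaf edges are good, and at most $3x_3$ edges are not good. Hence at least $x/4$ edges are good. A good edge meets at most two other edges, so the matching has at least $x/12$ edges. This also holds for $x=2$. The rounds therefore take linear time in total.

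The nodes of the dissection are the clusters of tree nodes that arise. Original nodes have level 1. A cluster formed in round $i$ has level $i+1$, and its children are the two clusters that were merged. This gives (D3).

The home of $v$ is the smallest cluster that includes all bags containing $v$. It can be found by scanning the tree edges in the order of their contraction. Adjacent vertices share a bag, and the clusters that include this bag form a chain, which gives (D1).

For a leaf $t$, the set $M_t$ lies in one bag. Otherwise it lies in both bags of the edge whose contraction formed $t$. A vertex of $\partial_t$ occurs in bags both inside and outside the cluster, so it lies in the bags at one of the at most three tree edges leaving it. This gives (D2). ∎

A *top-down order* lists the vertices so that $M_t$ precedes $M_{t'}$ whenever $t$ is a proper ancestor of $t'$.

**Lemma 11.** *Fix a top-down order.*

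*(i) The vertices of $\partial_t$ precede those of $I_t$.*

*(ii) If $C$ is connected and its first vertex has home $t$, then $C\subseteq I_t$.*

*(iii) The order has width at most $2b$.*

*Proof.* By (D1), the vertices of $\partial_t$ have their homes at proper ancestors of $t$, which gives (i). A connected set that meets $I_t$ and is not contained in it must meet $\partial_t$. So (i) implies (ii). If $v\in M_t$, then $C_v\subseteq I_t$ by (ii). Hence $\Gamma_v\subseteq M_t\cup\partial_t$, which gives (iii). ∎

### 4.2 Answering queries

Let $G_t$ be the graph on $I_t\cup\partial_t$ formed by the edges of $G$ with an end in $I_t$. Let $L_t$ be the graph on $M_t\cup\partial_t$ formed by the edges of $G[M_t\cup\partial_t]$ with an end in $M_t$. For a leaf, $G_t=L_t$. If $t$ has children $t_1,t_2$, then
$$G_t=L_t\cup G_{t_1}\cup G_{t_2},$$
and $G_{t_i}$ meets the other two graphs only in $\partial_{t_i}\subseteq V(L_t)$. All sets $\partial_t$ and graphs $L_t$ can be computed bottom-up in time $b^{O(1)}n$.

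In the same pass we store
$$H_t=\text{Reduce}(L_t\cup H_{t_1}\cup H_{t_2},\ \partial_t),$$
omitting the children at a leaf.

Now fix $t$ and $Q\subseteq V(G_t)$. A node $t'$ in the subtree of $t$ is *marked* if $I_{t'}$ meets $Q$. At most $|Q|\,h(t)$ nodes are marked, and they are found by walking up from the homes of the vertices in $Q\setminus\partial_t$.

**Algorithm 2: Query$(t,Q)$**

1. If $t$ is not marked, return $H_t$.
2. Let $F$ be the union of $L_t$ and the graphs Query$(t',Q)$ for the children $t'$ of $t$.
3. Return Reduce$(F,\ \partial_t\cup(Q\cap I_t))$.

When $t$ is marked, we also use the *skeleton* $J(t,Q)$. It is the union of the graphs $L_{t'}$ for marked $t'$ and the graphs $H_{t'}$ for unmarked children $t'$ of marked nodes.

**Proposition 12.** *Let $Q\subseteq V(G_t)$.*

*(i) Query$(t,Q)$ is a torso of $G_t$ containing $Q$. If all calls to Reduce returned sketches, it is a sketch of $(G_t,Q)$.*

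*(ii) If $t$ is marked, then $J(t,Q)$ is a torso of $G_t$. It contains $Q$ and all vertices with a marked home.*

*(iii) Both graphs are computed with $(b+|Q|)^{O(1)}h(t)$ operations and calls to Reduce. Each call is on a graph with $(b+|Q|)^{O(1)}$ vertices.*

*Proof.* Use induction over the tree, applying Lemma 6 once for each child. It shows that $H_t$ is a torso of $G_t$ containing $\partial_t$, and that Query$(t,Q)$ is a torso containing $\partial_t\cup(Q\cap I_t)$. If Reduce made no error, each is a sketch for the respective set. The same induction without the calls to Reduce gives (ii). For (iii), only marked nodes and their children are visited, and Proposition 9 bounds the size of every returned graph. ∎

## 5. Decomposition of bounded treewidth graphs

We first show how to improve a given decomposition, and then remove the assumption that one is given.

Fix $\beta<1$ and integers $z,s$ with
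$$\beta s+z+1\le s. \tag{2}$$
We use a subroutine **Separator**$(H,S)$, where $|S|\le s$ and $H$ has at most $s+s^3$ vertices. It either returns a $\beta$-balanced separator of $S$ in $H$ of size at most $z$, or fails. A call is *feasible* if $S$ has a $\frac23$-balanced separator of size at most $k+1$ in $H$.

### 5.1 Improving a given decomposition

The algorithm builds a new vertex order as a list $X$. Each component of $G-X$ has at most $s$ neighbors, and these are stored at the first vertex of the component. Here "first" always refers to the top-down order.

**Algorithm 3: Improve**

1. Compute a dissection, the graphs $H_t$, and a top-down order.
2. Set $S[u]\leftarrow\Gamma_u$ for every $u$, with $\Gamma_u$ taken in the top-down order. Let $X$ be empty.
3. Go through the vertices in top-down order. For each $v$ that is not in $X$ when its turn comes:
   - **(a)** Let $t$ be the home of $v$, and put $S\leftarrow S[v]$.
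   - **(b)** Put $H\leftarrow\text{Reduce}(\text{Query}(t,S),S)$ and $Z\leftarrow\text{Separator}(H,S)$. Stop if Separator fails.
   - **(c)** Put $Q\leftarrow S\cup Z\cup\{v\}$ and $J\leftarrow J(t,Q)$. Let $D$ be the component of $J-S$ containing $v$.
   - **(d)** Append the vertices of $Q\cap D$ to $X$.
   - **(e)** For each component $D'$ of $J[D]-Q$ containing a vertex whose home is marked for $Q$, let $u$ be the first vertex of $D'$ and set $S[u]\leftarrow N_J(D')$.
4. Return the tree decomposition given by the order $X$.

**Proposition 13.** *If Separator never fails, Improve returns a tree decomposition of width at most $s+z$ with $n$ nodes. If $\mathrm{tw}(G)\le k$ and all calls to Reduce return sketches, then every call to Separator is feasible.*

*Proof.* We maintain the following invariant for every component $C$ of $G-X$.

- $|N(C)|\le s$.
- If $u$ is the first vertex of $C$, then $S[u]=N(C)$.
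- For every other vertex $u$ of $C$, the entry $S[u]$ has its initial value.

The invariant holds at the start, when all these neighborhoods are empty.

Consider the step for $v$, and let $C$ be its component in $G-X$. All earlier vertices are in $X$, so $v$ is the first vertex of $C$ and $S=N(C)$. By Lemma 11, $C\subseteq I_t$. Consequently $S\subseteq V(G_t)$, and $C$ is a component of $G_t-S$. Since $G_t$ is a subgraph of $G$, the claim about feasibility follows from Proposition 12 and Lemma 7(ii).

By Lemma 7(i), $Z$ is a $\beta$-balanced separator of $S$ in $G_t$. By Lemma 2, $D=C\cap V(J)$. Hence step (d) appends exactly $(Z\cap C)\cup\{v\}$, and no component other than $C$ changes.

Let $C'$ be a component of $G[C]-Q$. Its neighbors lie in $Q$. Those outside $Z\cup\{v\}$ belong to $S$ and lie in the same component of $G_t-Z$ as $C'$. Therefore, by (2),
$$|N(C')|\le\beta s+z+1\le s .$$
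Let $u$ be the first vertex of $C'$. We check that $S[u]=N(C')$ after the step.

*Case I: $C'$ contains a vertex with a marked home.* By Lemma 11(ii), the home of $u$ is that node or one of its ancestors in the subtree of $t$. So it is marked, and $u\in V(J)$. By Lemma 2, $D'=C'\cap V(J)$ is a component of $J[D]-Q$, and its first vertex is $u$. Applying Lemma 2 to $Q\setminus\{y\}$ shows that a vertex $y\in Q$ is adjacent to $D'$ in $J$ exactly when it is adjacent to $C'$ in $G_t$. Thus step (e) writes $N(C')$ into $S[u]$.

*Case II: $C'$ contains no such vertex.* Let $t'$ be the home of $u$. Then $C'\subseteq I_{t'}$, and $I_{t'}$ is disjoint from $Q$. As $N(C')\subseteq Q$, we get $N(C')\subseteq\partial_{t'}$. All neighbors of $C'$ therefore precede $u$, so $C'=C_u$ and $N(C')=\Gamma_u$. Since $u\ne v$, the entry $S[u]$ still has this initial value.

Step (e) changes no other entries, so the invariant is preserved.

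Finally, consider a vertex $y$ appended in the step for $v$. After deleting the vertices before $y$ in $X$, its component lies in $C$. The neighbors of this component lie in $Q\setminus\{y\}$, which has size at most $s+z$. So the order $X$ has width at most $s+z$, and Lemma 1 applies. ∎

**Proposition 14.** *Given a decomposition of width $w$ with at most $n$ nodes, Improve makes at most $n$ calls to Separator. It makes $(w+s)^{O(1)}n$ other operations and calls to Reduce, each call on a graph with $(w+s)^{O(1)}$ vertices.*

*Proof.* Steps 1, 2 and 4 are covered by Lemmas 1, 10 and 11 and by the bottom-up pass of Section 4.2. By Proposition 12, the step for a vertex with home $t$ costs $(b+s)^{O(1)}h(t)$, including the graph searches in $J$. Each node is the home of at most $b$ vertices, so (1) gives the bound. ∎

### 5.2 The complete algorithm

The initial decomposition comes from a smaller graph, as in Bodlaender (1996). We can afford to lose a factor $O(k)$ in the width, which allows a short proof.

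**Lemma 15.** *In time $k^{O(1)}n$ one can either conclude that $\mathrm{tw}(G)>k$, or find a minor $G'$ of $G$ with at most $(1-\frac1{16k^2})n$ vertices and the following property. A tree decomposition of $G'$ of width $w$ with at most $|V(G')|$ nodes can be converted, in time $(k+w)^{O(1)}n$, into one of $G$ of width less than $(2k+1)(w+1)$ with at most $n$ nodes.*

*Proof.* Find a maximal matching. If it has at least $n/(16k^2)$ edges, contract them to obtain $G'$. Undoing the contractions at most doubles the bag sizes.

Otherwise the set $U$ of matched vertices has size less than $n/(8k^2)$, and its complement is independent. Call a vertex outside $U$ *heavy* if its degree exceeds $2k$, and *light* otherwise. For every pair in $U$ with a common light neighbor, select one such neighbor as a *witness*, using radix sort. Let $G'$ be induced by $U$, the heavy vertices and the witnesses.

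Suppose $\mathrm{tw}(G)\le k$. If there are $x$ heavy vertices, counting their edges gives $2kx\le k(x+|U|)$, so $x\le|U|$. For each $i\le2k$, contracting every light vertex into its $i$-th neighbor, when it has one, gives a minor on $U$. This minor has at most $k|U|$ edges. Every pair with a witness is an edge of one of these $2k$ minors. Hence
$$|V(G')|\le(2+2k^2)|U|<n/2 .$$
If this bound fails, we report $\mathrm{tw}(G)>k$.

Given a decomposition of $G'$, add the neighbors of each witness to every bag containing that witness. The result is still a tree decomposition, because the subtree of a witness meets the subtree of each of its neighbors. Bags now have size at most $(2k+1)(w+1)$.

For every deleted vertex $y$, any two of its neighbors now share a bag. Root the tree and consider the highest bag of each neighbor. The deepest of these bags contains all the neighbors, and we attach a new bag $N[y]$ to it. Isolated vertices are attached anywhere. ∎

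The *main algorithm* applies Lemma 15 repeatedly until the graph is empty, rejecting any graph with more than $k$ times as many edges as vertices. It then goes back through the sequence. At each stage it converts the current decomposition and calls Improve.

All graphs in the sequence are minors of $G$, and they have at most $16k^2n$ vertices in total. Every call to Improve receives width less than $(2k+1)(s+z+1)$. If $s=k^{O(1)}$, Proposition 14 gives the following summary.

> $(\ast)$ The main algorithm makes at most $16k^2n$ calls to Separator, and $k^{O(1)}n$ other operations and calls to Reduce. All calls are on graphs with at most $\nu_0=k^{O(1)}$ vertices.

**Theorem 16.** *There is a randomized algorithm that, given $G$ and $k$, runs in time $k^{O(1)}n$ and either rejects or outputs a tree decomposition of $G$ of width $O(k\sqrt{\log k})$. If $\mathrm{tw}(G)\le k$, it rejects with probability at most $1/n$.*

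We make two remarks before the proof.

**Remark.** The width depends only on the quality of Separator on graphs with $k^{O(1)}$ vertices. Any improvement of the ratio in Theorem 5 therefore carries over to linear time.

**Remark.** The treewidth need not be known. Trying $k=2,4,8,\dots$ increases the time and the width bounds by constant factors.

*Proof of Theorem 16.* Take $\beta=\frac34$, $z=\lceil c'k\sqrt{\log k}\,\rceil$ and $s=4z+4$, so that (2) holds. For a large enough constant $c'$,
$$c(k+1)\sqrt{\log(s+s^3)}\le z .$$
Implement Separator by repeating the algorithm of Theorem 5 until it returns a $\frac34$-balanced separator of size at most $z$, which is easy to check. Graphs with fewer than two vertices are trivial. Reject once $128k^2n$ trials have been used in total.

By $(\ast)$ and Proposition 9, the running time is $k^{O(1)}n$. By Proposition 13, any output is a valid decomposition of width at most $s+z$.

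Suppose $\mathrm{tw}(G)\le k$. There are $n^{O(1)}$ calls to Reduce. For a suitable $a$ in Proposition 9, the probability that one of them errs is at most $1/(2n)$. As long as none has erred, all calls to Separator are feasible, and each trial succeeds with conditional probability at least $\frac12$. At most $16k^2n$ successes are needed. By Hoeffding's inequality, the trials run out first with probability at most $e^{-36k^2n}\le1/(2n)$. ∎

## 6. Decomposition without randomness

When $n$ is exponentially larger than $k$, the two randomized subroutines can be tabulated in advance. Otherwise $\log n$ is polynomial in $k$, and logarithmic factors do no harm. We treat the two cases in turn.

**Theorem 17.** *There is a deterministic algorithm that, in time $k^{O(1)}n+2^{k^{O(1)}}$, either outputs a tree decomposition of width at most $4k+7$ or correctly reports that $\mathrm{tw}(G)>k$.*

*Proof.* Take $\beta=\frac23$, $z=k+1$ and $s=3k+6$, so that (2) holds and $s+z=4k+7$. Implement Reduce by exhaustive search for a smallest sketch, which meets the size bound by Proposition 9. Implement Separator by exhaustive search as well. It fails only on infeasible calls, and by Proposition 13 such a call proves that $\mathrm{tw}(G)>k$.

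Up to renaming vertices, there are $2^{O(\nu_0^2)}$ possible calls. All of them can be answered and stored in a binary trie in time $\tau=2^{O(\nu_0^2)}$. If $n\ge\tau$, build the trie, after which each call takes time $k^{O(1)}$. If $n<\tau$, perform each search directly, for a total of $2^{k^{O(1)}}n=2^{k^{O(1)}}$. The bound follows from $(\ast)$. ∎

For the remaining case we need a deterministic separator algorithm that is nearly linear on large graphs. It combines multiplicative weights, as in Garg and Könemann (2007), with region growing, as in Leighton and Rao (1999) and Garg, Vazirani and Yannakakis (1996).

**Lemma 18.** *Let $F$ have $\nu$ vertices and $\mu$ edges, and let $S$ be a set of $\sigma\ge1$ vertices. In deterministic time $(k+\sigma+\log\nu)^{O(1)}(\nu+\mu)$, one can either conclude that $\mathrm{tw}(F)>k$ or find a $\frac34$-balanced separator of $S$ of size at most $16(k+1)\ln(\sigma+1)$.*

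*Proof.* Give each vertex $v$ a length $\ell_v$, initially 1. The length of a path is the sum over all its vertices. Write $\Lambda=\sum_v\ell_v$ and $r=\Lambda/(8(k+1))$ for the current values.

Repeat the following round while some $a\in S$ is within distance $r$ of more than $3\sigma/4$ vertices of $S$. Take a shortest path from $a$ to each of these vertices. Multiply every $\ell_v$ by $1+f_v$, where $f_v$ is the fraction of the paths that contain $v$.

Each round increases $\Lambda$ by the average path length, which is at most $r$. Suppose $\mathrm{tw}(F)\le k$, and let $Z^*$ be a $\frac12$-balanced separator of $S$ of size at most $k+1$. At most $\sigma/2$ of the paths avoid $Z^*$, so $\sum_{v\in Z^*}f_v\ge\frac13$. After $j$ rounds,
$$(4/3)^j\le\prod_{v\in Z^*}\ell_v\le\Lambda^{k+1}\le\nu^{k+1}e^{j/8}.$$
Hence $j\le7(k+1)\ln\nu$. If more rounds occur, we report $\mathrm{tw}(F)>k$.

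Now fix the final lengths, and with them $\Lambda$ and $r$. While some $a\in S$ remains in the graph, compute distances $d(v)$ from $a$ in the remaining graph. For $0<\rho\le r$, define
$$B_\rho=\{v:d(v)<\rho\},\qquad Z_\rho=\{v:d(v)-\ell_v<\rho\le d(v)\},\qquad g(\rho)=\frac\Lambda\sigma+\int_0^\rho|Z_x|\,dx .$$
Since $g(r)/g(0)\le\sigma+1$ and $g'(\rho)=|Z_\rho|$ almost everywhere, some $\rho$ satisfies
$$|Z_\rho|\le g(\rho)\,\frac{\ln(\sigma+1)}r .$$
Such a $\rho$ is found by minimizing $|Z_\rho|/g(\rho)$ over $r$ and the finitely many points where $Z_\rho$ changes. Add $Z_\rho$ to the separator, and remove $B_\rho\cup Z_\rho$, which contains $a$.

All remaining neighbors of $B_\rho$ lie in $Z_\rho$. By the stopping rule of the first phase, $B_\rho$ contains at most $3\sigma/4$ vertices of $S$. The resulting separator is therefore $\frac34$-balanced.

There are at most $\sigma$ removals, and each $g(\rho)$ is at most $\Lambda/\sigma$ plus the length removed. So the separator has size at most $2\Lambda\ln(\sigma+1)/r=16(k+1)\ln(\sigma+1)$.

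The procedure makes $O(\sigma k\log(2\nu))$ shortest path computations on rationals with $O(k\log(2\nu)\log(2\sigma))$ bits, which gives the time bound. ∎

**Theorem 19.** *There is a deterministic algorithm that, in time $k^{O(1)}n$, either outputs a tree decomposition of width $O(k\log k)$ or correctly reports that $\mathrm{tw}(G)>k$.*

*Proof.* Write the additive term of Theorem 17 as $2^{k^a}$ for a constant $a$. If $n\ge2^{k^a}$, that theorem suffices. So assume that $\log_2n<k^a$.

Take $\beta=\frac34$, $z=\lceil c'k\log k\rceil$ and $s=4z+4$, with $c'$ so large that $16(k+1)\ln(s+1)\le z$. Run the main algorithm without sketches, changing two steps of Improve.

- In step (b), obtain $Z$ by applying Lemma 18 to $G_t$ and $S$. If $S$ is empty, take $Z=\emptyset$.
- In step (c), take $J=G_t$ and regard every node in the subtree of $t$ as marked.

The proof of Proposition 13 applies, with Case I only. A rejection in Lemma 18 is correct because $G_t$ is a subgraph of a minor of $G$.

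A step at node $t$ takes time $(k+\log n)^{O(1)}$ times the number of nodes in the subtree of $t$. The dissection has depth $O(\log n)$, so these numbers add up to $O(n\log n)$ over all $t$. At most $b=k^{O(1)}$ steps occur at each node. Summing over the stages of the main algorithm gives total time $(k+\log n)^{O(1)}n$, which is $k^{O(1)}n$. ∎

We close with the application mentioned in the introduction. The bipartite graph of a matrix joins row $i$ to column $j$ when the entry $(i,j)$ is nonzero. Given a tree decomposition of this graph of width $w$, Fomin et al. (2018) compute the rank, the determinant and a solution of a linear system with $O(w^3n)$ time and field operations, where $n$ counts rows and columns. Theorem 19 supplies the decomposition.

**Corollary 20.** *Let a matrix over a field have $n$ rows and columns in total, and be given by its nonzero entries. Suppose its bipartite graph has treewidth at most $k$. Then its rank, its determinant if it is square, and a solution of any solvable linear system with this matrix can be computed deterministically with $k^{O(1)}n$ time and field operations. No decomposition needs to be given.*
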